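\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\PP}{\mathbb{P}}
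\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ep}{\epsilon}
\newcommand{\Dre}{\Delta^{\mathrm{re}}_+}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ct}{ct}

\title[Mirror Symmetry for Kac--Moody Flag Varieties]{Mirror Symmetry for Kac--Moody Flag Varieties and Instanton Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study equivariant $\chi_y$-genera of spaces of based rational curves in the flag variety of a symmetrizable Kac--Moody algebra. Their generating series extends the K-theoretic vertex function of the cotangent bundle to a flag variety. We prove 3d mirror symmetry for this series in all types, including indefinite ones: passing to the Langlands dual algebra exchanges quantum and equivariant parameters. We also show that the series for a partial flag variety is the value of the dual series at a resonance locus. In affine type we find a closed product formula. It computes, to all orders, the K-theoretic instanton partition function with adjoint matter for every simple gauge group.
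\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
K-theoretic counts of rational curves produce $q$-hypergeometric series called vertex functions \cite{Ok}. They depend on quantum parameters, which record degrees, and on equivariant parameters. Three-dimensional mirror symmetry predicts that for a dual pair of spaces the two sets of variables trade places \cite{AO}. The vertex function of $T^*\mathbb{F}l_n$ solves the trigonometric Ruijsenaars--Schneider model in either set of variables, and it is the generating series of $\chi_y$-genera of Laumon spaces \cite{BFS,Kor}. Its mirror symmetry was proved in \cite{Din} and extended to bow varieties of finite type A in \cite{BD}. The algebraic counterpart is the duality of Macdonald functions \cite{Ch,NS}. For other finite types there is a duality of elliptic classes \cite{RW} and a conjectural geometric description of Macdonald polynomials \cite{BFS}.

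In gauge theory these results express the duality between the theories $T[G]$ and $T[G^\vee]$ \cite{GW}. Koroteev \cite{Kor} related $T^*\mathbb{F}l_n$ to ADHM moduli spaces by placing the equivariant parameters on a resonance locus. He also conjectured that affine Laumon spaces solve the elliptic Ruijsenaars--Schneider model; see \cite{Kor2,Lee} for recent proofs. Those spaces partially compactify spaces of curves in the flag variety of $\widehat{\mathfrak{sl}}_n$, and Shiraishi conjectured that their generating series is again self-dual \cite{Sh}. For exceptional groups no ADHM construction is available, and the partition function with adjoint matter has been computed recursively from conjectural blowup equations \cite{DLNW}.

\subsection{Goals of the Paper}
We show that mirror symmetry of vertex functions holds for every symmetrizable Cartan matrix. Let $\fg$ be the corresponding Kac--Moody algebra and $\fg^\vee$ the algebra with the transposed matrix. Let $\sV_\fg(\zeta,a)$ be the generating series of equivariant $\chi_y$-genera, $y=-\hbar^{-1}$, of the spaces of based maps from $\PP^1$ to the flag scheme of $\fg$ (Definition \ref{Def:V}). The variables $\zeta$ count degrees, $a$ lies in the maximal torus, and $q$ rotates $\PP^1$. Our results are the following.
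\begin{itemize}
\item \emph{Mirror symmetry} (Theorem \ref{Th:Mirror}). For every symmetrizable $\fg$,
$$\sV_\fg(\zeta,a)=\sV_{\fg^\vee}(a,\zeta).$$
\item \emph{Resonance} (Theorem \ref{Th:Resonance}). Let $J$ be a subdiagram of finite type. Up to an explicit product, the series of the corresponding partial flag scheme is $\sV_{\fg^\vee}$ with the equivariant parameters of the nodes in $J$ set to $\hbar^{-1}$.
\item \emph{Closed formula} (Theorem \ref{Th:Product}). In finite and affine types $\sV_\fg$ is an explicit ordered product of quantum dilogarithms over all positive rational slopes. This gives the $\chi_y$-genera of the moduli spaces of framed $G$-instantons for every simple $G$ (Corollary \ref{Cor:Inst}).
\end{itemize}
The first statement is the main one. Its difficulty lies in indefinite type, where the closed formula is false.

\subsection{Motivation}
The proof is guided by two known structures. Quantum difference equations are products over rational walls \cite{OS}, and BPS spectra are encoded by ordered products of quantum dilogarithms \cite{KS,GMN}. For a product over all slopes, the exchange of quantum and equivariant parameters is just inversion of the slope. We construct such a product $\Psi$ with values in the Hecke algebra. Its factors contain the coefficients which enter the Gindikin--Karpelevich formula for loop groups \cite{BKP}.

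On the geometric side we use graph spaces as in \cite{GL,BF}, the residue recursion of \cite{GL}, and the factorization lemma and rigidity arguments of \cite{Ok}. We expand $\sV_\fg$ in the components of $\Psi$, much as one expresses a $J$-function through an $I$-function. The correction which appears is not explicit, but we prove that it is symmetric.

\subsection{Structure of the Paper}
In Section \ref{Sec:Geom} we define the vertex function and determine its behavior in $q$. Section \ref{Sec:Hecke} constructs $\Psi$. Mirror symmetry is proved in Section \ref{Sec:Mirror}. Section \ref{Sec:Inst} treats partial flag schemes and instantons. The rank one computations are in Appendix \ref{Sec:P1}.

\section{Kac--Moody Flag Varieties and Vertex Functions}\label{Sec:Geom}

\subsection{Notation}
Let $\alpha_i,\alpha_i^\vee$, $i\in I$, be the simple roots and coroots of $\fg$. They freely generate lattices $\sQ,\sQ^\vee$ with positive cones $\sQ_+,\sQ_+^\vee$; heights are denoted by $|\cdot|$. Let $W$ be the Weyl group, $\Delta_+$ the positive roots with multiplicities, and $\Dre$ the real ones. The imaginary cone is
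$$\sK=\{\lambda\in\sQ\mid W\lambda\subset\sQ_+\}.$$
The torus $T$ has characters $a^\lambda$, $\lambda\in\sQ$. We put $a_i=a^{\alpha_i}$ and define $aq^\gamma$ by $(aq^\gamma)^\lambda=q^{\langle\lambda,\gamma\rangle}a^\lambda$. Degrees $\gamma\in\sQ^\vee$ are recorded by $z^\gamma$ or $\zeta^\gamma$. Throughout,
$$\tau=\hbar^{-1},\qquad z_i=\hbar\zeta_i,\qquad \Pi(x)=\frac{(q\tau x;q)_\infty}{(qx;q)_\infty}.$$
Infinite $q$-products are power series with coefficients in $\QQ(q,\hbar)$.

Fix $i\in I$. Every monomial $\zeta^\gamma a^\lambda$ is the product of $\zeta_i^{\langle\alpha_i,\gamma\rangle/2}a_i^{\langle\lambda,\alpha_i^\vee\rangle/2}$ and an $s_i$-invariant monomial. The coefficients of these invariant monomials in a series are called its \emph{$i$-components}. They are Laurent series in $\zeta_i^{1/2},a_i^{1/2}$.

All rational functions of $a$ below have coefficients in $\QQ(q,\hbar)$ and denominators which are products of binomials $1-q^ma^\lambda$. A pole along $a^\lambda=\mathrm{const}$, with $\lambda$ primitive, has \emph{direction} $\pm\lambda$. A function is \emph{bounded} if it has a finite limit along a generic translate of every one-parameter subgroup of $T\times\CC_q^\times$. When all $\lambda$ in the denominator lie in $\sQ_+$, we expand in powers of the $a_i$. Clearing denominators gives three facts which we use freely.
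\begin{itemize}
\item The expansion of a bounded function is supported in the cone spanned by these $\lambda$, since the Newton polytope of the numerator lies in that of the denominator.
\item If all coefficients of the expansion are regular, or vanish, at $q=q_0$, then the same holds for the function.
\item If all $i$-components are Laurent polynomials in $a_i^{1/2}$, there is no pole in direction $\alpha_i$.
\end{itemize}
We shall also use the following observation several times.
\begin{equation}\label{eq:twozeros}
\parbox{0.85\textwidth}{Let $f(q)$ be rational, finite at $\infty$, and zero at $q=0$ and $q=\hbar$. If $(1-q)f$ has no poles at finite nonzero $q$, then $f=0$.}
\end{equation}
Indeed, $(1-q)f$ is a polynomial of degree at most one with two zeros.

Let $\Exp f=\exp\sum_{k\ge1}\frac1kf(q^k,\hbar^k,\zeta^k,a^k,\dots)$, with inverse $\Log$. A series is \emph{integral} if its coefficients lie in $\ZZ[q^{\pm1},\hbar^{\pm1}]$. It is \emph{admissible} if it equals $\Exp(h/(1-q))$ with $h$ integral. We need two known results.

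\begin{lemma}\label{Lem:Adm}
\textup{(a) \cite[\S5.3]{Ok}} Let $\mathcal F_n$ be $\ZZ/2$-graded coherent sheaves on $\Sym^n\mathbb A^1$, equivariant for $\CC_q^\times$ and for a torus acting trivially, with $\mathcal F_0=\CC$. Suppose that over pairs of disjoint divisors there are associative and commutative isomorphisms $\mathcal F_{m+n}\simeq\mathcal F_m\boxtimes\mathcal F_n$. Then $\sum u^n\chi(\mathcal F_n)=\Exp\sum_{n>0} u^n\chi(\mathbb A^1,\mathcal E_n)$ for some equivariant K-classes $\mathcal E_n$. In particular this series is admissible.

\textup{(b) \cite[\S6.1]{KS}} If a series $\sum_\nu c_\nu u^\nu$ in several variables is admissible and $\mathsf b$ is a quadratic form with integer coefficients, then $\sum_\nu q^{\mathsf b(\nu)}c_\nu u^\nu$ is admissible.
\end{lemma}

\subsection{Flag Schemes}
Let $J\subset I$ generate a finite subgroup $W_J$, with positive roots $\Delta_J$ and lattices $\sQ_J,\sQ_J^\vee$. Let $X_J$ be the thick flag scheme of Kashiwara \cite{Kas,BFG}; complete flags correspond to $J=\varnothing$. It is covered by $T$-stable charts $O_w$ centered at the fixed points $w\in W/W_J$. The chart $O_w$ is a torsor under the pro-unipotent group $N_w$ with roots $-w(\Delta_+\setminus\Delta_J)$. Our convention is that the cotangent weights at the base point $w=1$ are $a^\alpha$, $\alpha\in\Delta_+\setminus\Delta_J$.

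The completed Lie algebra acts on $X_J$ and spans every tangent space. The scheme $X_J$ contains the finite-dimensional projective Schubert varieties. Their irreducible $T$-stable curves are the $SL_2$-orbits joining $w$ to $s_\beta w$ for real $\beta$ \cite[\S12.1]{Kum}. The curve joining $1$ to $s_\beta$ has degree $\beta^\vee\in\sQ^\vee/\sQ^\vee_J$.

\begin{lemma}\label{Lem:Thin}
Let $\sigma$ be a cocharacter of $T$ in the interior of the Tits cone. Every complete $\sigma$-stable curve in $X_J$ lies in a Schubert variety.
\end{lemma}
\begin{proof}
We may assume that $\sigma$ is dominant. It has finite stabilizer \cite[Prop.~3.12]{Kac}, so it defines a parabolic subgroup $P_\sigma$ of finite type. A point of the curve has limits under $\sigma$ at both ends. Take the end at which coordinates of positive weight blow up, and a chart $O_w$ containing this limit. The point lies in $O_w$ and its coordinates of positive weight vanish. So it lies in $P_\sigma w$, a finite union of Schubert cells. Finitely many charts cover the curve.
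\end{proof}

\subsection{Based Maps}
Let $\cG^d$ be the stack of genus zero stable maps $C\to\PP^1\times X_J$ of degree $(1,d)$ which have no bubble over $\infty$ and take the value $1$ there. Let $D\subset\cG^d$ be the locus of reducible curves. Its complement is the space of based maps $\PP^1\to X_J$. Let $\cM^d$ be the stack of one-pointed genus zero stable maps to $X_J$ which send the marked point to $1$. We write $L$ for the cotangent line at that point.

\begin{lemma}
The stacks $\cG^d$ and $\cM^d$ are smooth, Deligne--Mumford and locally of finite type. Reducible curves form normal crossing divisors in them. The fixed locus of $T\times\CC_q^\times$ in $\cG^d$ is proper.
\end{lemma}
\begin{proof}
Let $U$ be a finite union of charts. For large $m$ the group $N^{(m)}$ with roots $-\alpha$, $|\alpha|\ge m$, has finite codimension in all the corresponding $N_w$. So $U/N^{(m)}$ is a smooth scheme of finite type. For a smooth point $x$ on a genus zero curve we have $H^\bullet(C,\mathcal O(-x))=0$. Hence based maps $f$ to $U/N^{(m)}$ lift uniquely to $U$, also in families. The pullback $f^*\mathcal T$ of the tangent bundle is globally generated, so $H^1(f^*\mathcal T(-x))=0$. Our stacks are therefore smooth over the corresponding stacks of curves. By Lemma \ref{Lem:Thin}, fixed maps of degree $d$ land in a finite union of $T$-stable curves, because only finitely many of those of bounded degree pass through each fixed point.
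\end{proof}

For a smooth stack with boundary $D$ put $\cK=\sum_p(-\tau)^p\,\Omega^p(\log D)(-D)$. This is the usual expression for the motivic Chern class of the complement of $D$ \cite{BSY}.

\begin{definition}\label{Def:V}
The vertex function of $X_J$ is $V_J(z,a)=\sum_dz^dV_J^d(a)$, where $V_J^d=\chi(\cG^d,\cK)$ is defined by localization with respect to $T\times\CC_q^\times$, and $q$ is the weight of $T_0^*\PP^1$. For complete flags we write
$$\sV(\zeta,a)=\sV_\fg(\zeta,a)=V_\varnothing(\hbar\zeta,a).$$
\end{definition}

\subsection{Properties of the Vertex Function}
For a virtual character put $\Phi(\sum\pm u)=\prod\big(\frac{1-\tau u}{1-u}\big)^{\pm1}$. For $\beta\in\Dre$ and $k\ge1$ let $H_{\beta,k}=\{q^ka^\beta=1\}$. On this hypersurface $s_\beta a=aq^{k\beta^\vee}$. For $\beta\notin\Delta_J$ set
$$N^J_{\beta,k}=\frac q{1-q}\sum_{\alpha\in\Delta_+\setminus\Delta_J}(a^\alpha-a^{s_\beta\alpha})\Big|_{H_{\beta,k}},\qquad C^J_{\beta,k}=(1-\tau)\,\Phi(N^J_{\beta,k}-1).$$
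All but finitely many terms cancel before the restriction. The result is a character which contains $1$ exactly once, coming from $\alpha=\beta$. Consider the recursion
\begin{equation}\label{eq:Rec}
(1-q^ka^\beta)F(z,a)\big|_{H_{\beta,k}}=C^J_{\beta,k}\,z^{k\beta^\vee}F(z,s_\beta a).
\end{equation}

\begin{proposition}\label{Prop:Geom}
\textup{(i)} For $d\ne0$ the function $V_J^d$ vanishes at $q=0$ and $q=\hbar$, and is finite at $q=\infty$. Its poles in $q$ lie at roots of unity and on the $H_{\beta,k}$ with $\beta\in\Dre\setminus\Delta_J$. The latter are simple, and $V_J$ satisfies \eqref{eq:Rec}.

\textup{(ii)} $V_J^d$ is bounded, and its $q$-independent poles have directions in $\sK$. In particular it is a power series in the $a_i$.

\textup{(iii)} $V_J$ is admissible.
\end{proposition}

\begin{proof}
(i) All fixed points lie in the boundary divisor $\mathbb A^1\times\cM^d$, on which the main component is constant and carries one tree of bubbles. Its conormal bundle is $qL$. Hence
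\begin{equation}\label{eq:Jfun}
V_J^d=(1-\tau)\frac{1-\tau q}{1-q}\;\chi\Big(\cM^d,\cK\otimes\frac{qL}{1-qL}\Big).
\end{equation}
This gives the behavior at $0,\hbar,\infty$. If the marked point of a $T$-fixed map is on a contracted component, then $L$ has trivial weight and the poles are at roots of unity.

Otherwise the marked point $x$ is on a $k$-fold cover $C_1$ of the curve from $1$ to $s_\beta$. Taking invariants of the deck group averages over the $k$ values $L=\ell$ with $\ell^k=a^\beta$. So the pole is simple, and after multiplication by $1-q^ka^\beta$ the average of $q\ell/(1-q\ell)$ becomes evaluation at $\ell=q^{-1}$. At this value the Lefschetz formula gives $N^J_{\beta,k}$ for the character of $H^0(C_1,f^*\mathcal T(-x))^*$.

If $C=C_1$, the automorphisms of $(C_1,x)$ remove the weights $1$ and $q$. The residue is then $(1-\tau)\Phi(q)\Phi(N^J_{\beta,k}-1-q)=C^J_{\beta,k}$. If $C=C_1\cup C_2$, only the weight $1$ is removed. The curve $C_2$ varies in the analog $\cM'$ of $\cM^{d-k\beta^\vee}$ based at $s_\beta$, and smoothing the node is a boundary direction with conormal line $\ell^{-1}L'=qL'$. The residue is
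$$C^J_{\beta,k}\cdot(1-\tau)\Phi(q)\,\chi\Big(\cM',\cK\otimes\frac{qL'}{1-qL'}\Big)=C^J_{\beta,k}V_J^{d-k\beta^\vee}(s_\beta a).$$

(ii) Split the conormal bundle of a fixed component into the conormal directions $N'$ of the branches of $D$ containing it, and the rest $N''$. The integrand depends on the equivariant parameters only through
$$\frac{\det N'}{\lambda_{-1}N'}\cdot\frac{\lambda_{-\tau}N''}{\lambda_{-1}N''},$$
which is bounded.

Let $\lambda\notin\pm\sK$ be primitive. It takes both signs on the interior of the Tits cone, which is convex. So the torus $S=\ker\lambda$ contains a cocharacter as in Lemma \ref{Lem:Thin}. Thus $(\cM^d)^S$ is a countable union of proper closed substacks, formed by maps to Schubert varieties. Each of its connected components is smooth, hence irreducible, hence contained in one of these substacks. Therefore \eqref{eq:Jfun} can be computed by localization to finitely many proper components of $(\cM^d)^S$. The resulting denominators involve only characters which are nontrivial on $S\times\CC_q^\times$. So there is no $q$-independent pole in direction $\lambda$.

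(iii) We use the factorization of \cite[\S2]{BFG}. A torsor on $\PP^1$ under $N_1$, trivialized at $\infty$, is uniquely trivial. So a point of $\cG^d$ is the same as such a torsor together with a based stable section of the associated $X_J$-bundle. The section leaves $O_1$ over a divisor of degree $|d|$ in $\mathbb A^1$, and it trivializes the torsor elsewhere. Data with disjoint divisors can therefore be glued. This gives equivariant factorization isomorphisms compatible with $D$.

They restrict to the $T$-fixed loci, which are proper over $\Sym^{|d|}\mathbb A^1$. Split the conormal bundles of these loci as $N_+\oplus N_-$ by a generic linear function positive on $\sQ_+\setminus0$. The expansion of the localization integrand is
$$\cK\otimes\Sym N_+\otimes\Sym N_-^*\otimes\det N_-^*[\operatorname{rk}N_-].$$
It factorizes, and in each degree its $T$-weight spaces are coherent with weights bounded below. Apply Lemma \ref{Lem:Adm}(a) to its direct images, weight by weight.
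\end{proof}

\begin{lemma}\label{Lem:Unique}
Let $S=1+\sum_{d\ne0}z^dS^d$, where the $S^d$ are rational functions which expand in power series in $a$. Suppose that $S$ has the properties in Proposition \ref{Prop:Geom}\textup{(i)}, and that the coefficients of $(1-q)\Log S$ are regular at roots of unity. Then $S=V_J$.
\end{lemma}
\begin{proof}
Suppose that the series agree below degree $d$, and let $f=S^d-V_J^d$. By \eqref{eq:Rec}, $f$ has no poles on the $H_{\beta,k}$. It is the coefficient of $z^d$ in $\Log S-\Log V_J$, so $(1-q)f$ is regular at roots of unity. Now use \eqref{eq:twozeros}.
\end{proof}

\section{Hecke Algebras and Products over Slopes}\label{Sec:Hecke}
Until Section \ref{Sec:Inst} we take $J=\varnothing$ and omit it from the notation.

\subsection{Difference Operators}
Let $Y^\lambda\zeta^\gamma=q^{\langle\lambda,\gamma\rangle}\zeta^\gamma Y^\lambda$ and $Y_i=Y^{\alpha_i}$. We identify a series $F=\sum\zeta^\gamma F^\gamma(a)$ with the operator $\sum\zeta^\gamma F^\gamma(Y)$. The operator product of $F'$ and $F$ is then the series
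\begin{equation}\label{eq:star}
\sum_{\gamma,\gamma'}\zeta^{\gamma+\gamma'}F'^{\gamma'}(aq^\gamma)F^\gamma(a).
\end{equation}
Multiplying a series by a function of $\zeta$, or of $a$, is left, or right, operator multiplication. A fraction of two series always denotes their ordinary quotient.

We say that $F$ satisfies $(R_\beta)$ if its poles in direction $\beta$ are simple, lie on the $H_{\beta,k}$, and obey \eqref{eq:Rec}. By \eqref{eq:star}, this property is preserved under left multiplication by an operator without poles in direction $\beta$. By Proposition \ref{Prop:Geom}, $\sV$ satisfies $(R_\beta)$ for all $\beta\in\Dre$.

\subsection{Rank One}
Here $Y\zeta=q^2\zeta Y$. We allow half-integer powers of $\zeta$ and $Y$, and adjoin $q^{1/4}$ when necessary. Put
$$E^+(x)=\frac{(x;q)_\infty(qx;q)_\infty}{(\hbar x;q)_\infty(q\tau x;q)_\infty}=\Exp\frac{(\hbar-1)(1-\tau q)x}{1-q},\qquad E^-(x)=\frac{1-\hbar x}{1-\tau x}E^+(x).$$
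The substitution $\hbar\leftrightarrow\tau$ exchanges $E^+$ and $E^-$. For $r=n/m>0$ in lowest terms let $x_r=q^{mn}\zeta^mY^n$, and define
$$\phi^\pm=\prod_{r\in\QQ_{>0}}E^\pm(x_r).$$
In every product over slopes, $r$ increases from left to right. We write $\phi^\pm_{<r}$ and so on for partial products. Bringing $\phi^\pm$ to normal order twists its coefficients by an integer quadratic form, so $\phi^\pm$ is admissible by Lemma \ref{Lem:Adm}(b).

Let $\Lambda_+(x)$ be the ring of Laurent polynomials in $x^{1/2}$ invariant under $x\mapsto x^{-1}$. Put
$$\Lambda_-=(x^{-1/2}-\hbar x^{1/2})\Lambda_+,\qquad \Lambda^{++}=\Lambda_+,\quad\Lambda^{+-}=\Lambda^{-+}=\Lambda_-,\quad\Lambda^{--}=\frac{1-\hbar x}{1-\tau x}\Lambda_+ .$$
The space of all Laurent polynomials is $\Lambda_+\oplus\Lambda_-$. Let $s$ be the automorphism inverting $\zeta$ and $Y$, and let $\hat E^+=E^+$, $\hat E^-=-\tau E^-$.

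\begin{definition}\label{Def:A}
For signs $\ep,\ep'$ let $\cA^{\ep\ep'}$ be the space of Laurent series $Z$ in $\zeta^{1/2},Y^{1/2}$ such that
\begin{enumerate}
\item[(a)] each power of $\zeta$ in the operator $Z(\phi^{\ep'})^{-1}$ has a Laurent polynomial coefficient;
\item[(b)] the operator $R=(\phi^\ep)^{-1}Z$ contains finitely many powers of $\zeta$, has rational coefficients, and satisfies $R=\hat E^\ep(Y)\,s(R)\,\hat E^{\ep'}(Y)^{-1}$.
\end{enumerate}
\end{definition}
The last equation involves only the rational functions $\hat E^\ep(q^kY)/\hat E^{\ep'}(Y)$. The product $Z\circ Z'=Z(\phi^{\ep'})^{-1}Z'$ maps $\cA^{\ep\ep'}\times\cA^{\ep'\ep''}$ to $\cA^{\ep\ep''}$. The next statement is proved in Appendix \ref{Sec:P1}.

\begin{proposition}\label{Prop:RankOne}
\textup{(1)} The series $\phi^\pm(\zeta,a)$ are symmetric in $\zeta$ and $a$, the quotient $\phi^-/\phi^+$ is integral, and
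\begin{equation}\label{eq:phi}
\phi^+=\frac{(\hbar\zeta;q)_\infty}{(q\zeta;q)_\infty}\,{}_2\phi_1(q\tau,q\tau a;qa;q,\hbar\zeta)=\Pi(\zeta)\,{}_2\phi_1(\hbar,\hbar a;qa;q,q\tau\zeta).
\end{equation}
\textup{(2)} $\phi^\ep_{<r}\,E^+(x_r)f(x_r)\,\phi^{\ep'}_{>r}\in\cA^{\ep\ep'}$ for all $r>0$ and $f\in\Lambda^{\ep\ep'}$.

\noindent\textup{(3)} $\Lambda_\ep(\zeta)\phi^\ep\subset\cA^{+\ep}$ and $\phi^\ep\Lambda_\ep(Y)\subset\cA^{\ep+}$.

\noindent\textup{(4)} The term of lowest order in $\zeta$ of a nonzero element of $\cA^{++}$ is $\zeta^{-m/2}f(a)$, where $m\ge0$, $f$ is a Laurent polynomial, and $f\in\Lambda_+$ if $m=0$. As a space of series,
$$\cA^{++}=\Lambda_+(\zeta)\Lambda_+(a)\,\phi^+\oplus\Lambda_-(\zeta)\Lambda_-(a)\,\phi^- .$$
\textup{(5)} For $Z\in\cA^{++}$ the coefficient of each power of $a$ is rational in $\zeta^{1/2}$, and $Z|_{\zeta=\tau}\in\Lambda_+(a)\Pi(a)$.
\end{proposition}

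\textbf{Example.} We have $\sV_{\mathfrak{sl}_2}=\phi^+$. Indeed, the first ${}_2\phi_1$ in \eqref{eq:phi} is $\sum_dz^d\Phi\big((1+a)(q+\dots+q^d)\big)$. This gives \eqref{eq:Rec} with $N_{\alpha,k}=q^{1-k}+\dots+q^k$. The behavior at $q=0,\hbar,\infty$ is visible from \eqref{eq:phi}, so Lemma \ref{Lem:Unique} applies. The second ${}_2\phi_1$ is the vertex function of $T^*\PP^1$ in \cite{Kor}.

\subsection{The Hecke Algebra}
Let $\cH$ be the Hecke algebra of $W$, with basis $T_w$ and relations $(T_i-\tau)(T_i+1)=0$. Consider any symmetrizable root system with Weyl group $W$, written multiplicatively with simple roots $x_i$. The algebra $\cH$ acts on functions of $x$ by the Demazure--Lusztig operators
$$\sT_i=(1+s_i)c(x_i)-1=\tau+c(x_i^{-1})(s_i-1),\qquad c(x)=\frac{1-\tau x}{1-x}.$$
When $i$ is fixed, we write $e_+$ and $e_-$ for the idempotents on which $T_i=\tau$ and $T_i=-1$. On $i$-components which are Laurent polynomials they act as the projections to $\Lambda_\pm(x_i)$.

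Write the operator of $h\in\cH$ as $\sum_vh_v(x)v$, and put $b(h)=h_1$. Define
$$B(x)=\sum_{w\in W}\tau^{-\ell(w)}b(T_w)\,T_{w^{-1}}.$$
The degree bound in the next lemma is a version of a lemma of Cherednik used in \cite{BKP}.

\begin{lemma}\label{Lem:B}
\textup{(1)} $b(T_w)=b(T_{w^{-1}})$ is a power series in $x$ whose terms have degree at least $\ell(w)/2$. Thus $B\in\cH[[x]]$ and $B(0)=1$.

\noindent\textup{(2)} If $x_j=0$ for all $j\ne i$, then $B=c(x_i)\big(e_++\frac{1-\hbar x_i}{1-\tau x_i}e_-\big)$.

\noindent\textup{(3)} The $i$-components of $e_\ep Be_{\ep'}/c(x_i)$ lie in $\Lambda^{\ep\ep'}(x_i)\otimes e_\ep\cH e_{\ep'}$.
\end{lemma}

\begin{proof}
The anti-automorphism which fixes functions and sends $s_i$ to $c(x_i^{-1})c(x_i)^{-1}s_i$ fixes every $\sT_i$ and preserves $b$. Hence $b(T_w)=b(T_{w^{-1}})$. For $v\alpha_i=\pm\beta$ with $\beta>0$, put $y=(1-\tau)x^\beta/(1-x^\beta)$. Then
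\begin{equation}\label{eq:walk}
v\sT_i=\begin{cases}\tau vs_i+y\,(v-vs_i),&v\alpha_i>0,\\ vs_i+(\tau-1)v-y\,(v-vs_i),&v\alpha_i<0.\end{cases}
\end{equation}
Expand $\sT_w$ along a reduced word. Follow the element $u=vw'$, where $v$ is the current group element and $w'$ is the unread part of the word. Initially $u=w$, and in a term of $b(T_w)$ we end with $u=1$. A step to $vs_i$ preserves $u$, while staying at $v$ replaces $u$ by $s_\beta u$. A stay without the factor $y$ has $v\alpha_i<0$; then $u^{-1}\beta>0$, so $s_\beta u>u$ in the Bruhat order. Since $\ell(s_\beta)<2|\beta|$, this proves (1). It also shows that only $w=1,s_i$ contribute in (2), and these two terms give the stated formula.

For (3), recall that the only poles of $h_v$ are simple poles along $x^\beta=1$, where $h_v+h_{s_\beta v}$ is regular \cite{GKV}. This follows from \eqref{eq:walk} by induction on length. The standard trace on $\cH$ satisfies $\operatorname{tr}(Bh)=b(h)$, so it suffices to compute $b$ on the spaces $e_{\ep'}\cH e_\ep$. By the anti-automorphism, the two mixed cases agree.

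Write $s=s_i$, $c=c(x_i)$ and $\bar c=c(x_i^{-1})=\tau(1-\hbar x_i)/(1-x_i)$. Then $e_+$ is proportional to $(1+s)c$, and $e_-$ to $\bar c(s-1)$. So elements of $e_+\cH e_+$, $e_-\cH e_-$ and $e_-\cH e_+$ have the respective forms
$$(1+s)h'(1+s)c,\qquad \bar c(s-1)h'(s-1),\qquad \bar c(s-1)h'(1+s)c,$$
where the only pole of $h'$ in direction $\alpha_i$ is at $x_i=1$. Hence $b(h)$ is $cf$, $\bar cf$ or $c\bar cf$, with $f$ invariant under $s$ in the first two cases and anti-invariant in the third. As $b(h)$ has at most a simple pole at $x_i=1$, the function $f$ has no pole in direction $\alpha_i$. Since $\bar c\,(x_i^{-1/2}-x_i^{1/2})=\tau(x_i^{-1/2}-\hbar x_i^{1/2})$, we obtain the spaces $\Lambda^{\ep\ep'}$. Finally, $f$ is a power series, so its symmetry bounds the degree of a given $i$-component independently of $h$. By (1), each component involves only finitely many $T_w$.
\end{proof}

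\subsection{The Product}
Choose positive integers $d_i$ such that $d_i\langle\alpha_i,\alpha_j^\vee\rangle$ is symmetric. The map $\iota(\alpha_i^\vee)=d_i\alpha_i$ is $W$-equivariant and defines an invariant form $(\gamma,\gamma')=\langle\iota\gamma,\gamma'\rangle$ on $\sQ^\vee$. For $r\in\QQ_{>0}$ and $\beta\in\Dre$ write $r(\beta^\vee,\beta^\vee)/2=n/m$ in lowest terms, and put
\begin{equation}\label{eq:xbeta}
x_{\beta,r}=q^{mn}\zeta^{m\beta^\vee}Y^{n\beta}.
\end{equation}
For fixed $r$ these operators commute. A monomial in them of $\zeta$-degree $\gamma$ equals $q^{r(\gamma,\gamma)/2}\zeta^\gamma Y^{r\iota\gamma}$. Since $m$ and $n$ are coprime, $s_i$ multiplies $x_{\alpha_j,r}$ by an integer power of $x_{\alpha_i,r}$. Thus the $x_{\beta,r}$ are the positive real roots of a root system with Weyl group $W$ and simple roots $x_{\alpha_i,r}$. Let $B_r$ be the element $B$ of this system, and define
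$$\bE_r=B_r\prod_{\beta\in\Dre}\frac{E^+(x_{\beta,r})}{c(x_{\beta,r})},\qquad \Psi=\prod_{r\in\QQ_{>0}}\bE_r=\sum_{w\in W}\Psi_w(\zeta,a)T_w .$$
Here $\cH$ commutes with $\zeta$ and $Y$. Let $\phi_i^\pm=\phi^\pm(\zeta_i,a_i)$.

\begin{proposition}\label{Prop:Psi}
\textup{(1)} If $\Psi^\vee$ is the same product for $\fg^\vee$, then $\Psi^\vee_w(a,\zeta)=\Psi_{w^{-1}}(\zeta,a)$.

\noindent\textup{(2)} The coefficient of $\zeta^\gamma$ in $\Psi$ is a finite combination of the $T_w$ with bounded rational coefficients. Their poles have directions in $\sQ_+$. Those with directions in $\sK$ come from factors $1-q^{-m}a^\lambda$ with $m\ge0$.

\noindent\textup{(3)} The $i$-components of $e_\ep\Psi e_{\ep'}$ lie in $\cA^{\ep\ep'}\otimes e_\ep\cH e_{\ep'}$. The part of $\Psi$ with $\zeta$-degree in $\ZZ\alpha_i^\vee$ is $\phi_i^+e_++\phi_i^-e_-$.
\end{proposition}

\begin{proof}
(1) Consider the anti-isomorphism which exchanges $\zeta$ and $Y$ and sends $T_w$ to $T_{w^{-1}}$. It preserves normal order. It exchanges $m$ and $n$ in \eqref{eq:xbeta}, so it sends slope $r$ to slope $\mathrm{const}/r$ if the $d_i$ for $\fg^\vee$ are chosen inversely proportional to those for $\fg$. By Lemma \ref{Lem:B}(1) it matches the factors of the two products.

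(2) Let $\bE_r^\gamma\in\cH$ be the coefficient of $q^{r(\gamma,\gamma)/2}\zeta^\gamma Y^{r\iota\gamma}$ in $\bE_r$. It is finite at $q=0,\infty$, and $\bE^\gamma_{r+1}=\bE_r^\gamma$. Normal ordering gives
\begin{equation}\label{eq:chains}
\Psi^\gamma=\sum\bE_{r_1}^{\gamma_1-\gamma_2}\bE_{r_2}^{\gamma_2-\gamma_3}\cdots\bE_{r_k}^{\gamma_k}\prod_{j=1}^k\frac{u_j^{\,r_j-r_{j-1}}}{1-u_j},\qquad u_j=q^{(\gamma_j,\gamma_j)/2}a^{\iota\gamma_j}.
\end{equation}
The sum is over chains $\gamma=\gamma_1>\dots>\gamma_k>0$ and slopes with $r_0=0$ and $0<r_j-r_{j-1}\le1$. It is finite, since $\bE_r^\gamma=0$ unless $r\iota\gamma\in\sQ$. Each term is bounded. If $\iota\gamma_j\in\sK$, then its $W$-conjugate of minimal height is antidominant, so $(\gamma_j,\gamma_j)\le0$.

(3) Write $\bE_r=\bE_r^0+\bE_r'$, where $\bE_r^0$ is the part with $\zeta$-degree in $\ZZ\alpha_i^\vee$. By Lemma \ref{Lem:B}(2) we have $\bE_r^0=E^+(x_{\alpha_i,r})e_++E^-(x_{\alpha_i,r})e_-$. This gives the second claim. The reflection $s_i$ permutes $\Dre\setminus\{\alpha_i\}$. So, by Lemma \ref{Lem:B}(3), the $i$-components of $e_\ep\bE_r'e_{\ep'}$ have coefficients in $E^+\Lambda^{\ep\ep'}$. Expanding $\Psi$ gives a sum of $\circ$-products of the elements
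$$\Big(\prod_{r'<r}\bE^0_{r'}\Big)\bE_r'\Big(\prod_{r'>r}\bE^0_{r'}\Big),$$
finite in each $i$-component. The $s_i$-invariant monomials commute with $\zeta_i$ and $Y_i$, so Proposition \ref{Prop:RankOne}(2) applies.
\end{proof}

\section{Mirror Symmetry}\label{Sec:Mirror}

\subsection{Expansion of the Vertex Function}
Let $\cN$ be the space of bounded rational functions of $a$ whose denominators are products of factors $1-q^{-m}a^\lambda$ with $m\ge0$ and $0\neq\lambda\in\sK$. Such a function is a power series supported in $\sK$, so its $i$-components are Laurent polynomials. Because $m\ge0$, each coefficient of this series is finite at $q=\infty$.

The operators $\sT_i^a$, acting in the variables $a$, preserve $\cN$. We write this as a right action, $f\cdot T_w=\sT^a_{w^{-1}}f$. For $f\in\cN[[\zeta]]$ put
$$\cI(f)=\sum_{w\in W}\Psi_w(\zeta,a)\,(f\cdot T_w),$$
with the ordinary product of series. This map commutes with multiplication by $\zeta^\gamma$ and preserves terms of lowest order in $\zeta$.

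\begin{lemma}\label{Lem:Rec}
For $f\in\cN$ the series $\cI(f)$ satisfies $(R_\beta)$ for all $\beta\in\Dre$. Its other poles have directions in $\sK$.
\end{lemma}

\begin{proof}
Fix $i$. By linearity we may assume $f=f\cdot e_\ep$. If $h\in\cH e_{\ep'}$, the $i$-components of $f\cdot h$ lie in $\Lambda_{\ep'}$. By Propositions \ref{Prop:Psi}(3) and \ref{Prop:RankOne}(3), those of $F=\cI(f)$ lie in $\cA^{\ep+}$.

Condition (a) of Definition \ref{Def:A} says that $F$ is an operator product $F'\phi_i^+$, where $F'$ has no poles in direction $\alpha_i$. Since $\phi_i^+$ satisfies $(R_{\alpha_i})$, so does $F$. Condition (b) says that the operator $R=(\phi_i^\ep)^{-1}F$ obeys
\begin{equation}\label{eq:refl}
R^\gamma(a)=\frac{\hat E^\ep(q^{\langle\alpha_i,\gamma\rangle}a_i)}{E^+(a_i)}\,R^{s_i\gamma}(s_ia).
\end{equation}
This is an identity of rational functions, because $s_i$ commutes with expansion in the $a_j$, $j\ne i$. Apart from $\alpha_i$, the series $F$ and $R$ have the same pole directions and satisfy the same conditions $(R_\beta)$.

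Suppose that $(R_\beta)$ holds for some $\beta\ne\alpha_i$. Put $\beta'=s_i\beta$ and $m=k\langle\alpha_i,\beta'^\vee\rangle$, so that $k|\beta'^\vee|=k|\beta^\vee|+m$. Substituting \eqref{eq:refl} into both sides of \eqref{eq:Rec} gives a recursion on $H_{\beta',k}$ with the constant
$$C_{\beta,k}(s_ia)\cdot\tau^m\frac{E^+(q^ma_i)}{E^+(a_i)}.$$
On the other hand, $s_i$ permutes $\Delta_+\setminus\{\alpha_i\}$, so
$$N_{\beta',k}(a)-N_{\beta,k}(s_ia)=\frac q{1-q}\big((1-q^m)a_i-(1-q^{-m})a_i^{-1}\big).$$
The value of $\Phi$ on the right side is $\tau^mE^+(q^ma_i)/E^+(a_i)$. This telescopes from the case $m=1$, in which both sides equal $\tau\frac{(1-\hbar a_i)(1-q\tau a_i)}{(1-a_i)(1-qa_i)}$. So the constant is $C_{\beta',k}$. The validity of $(R_\beta)$ for all $f\in\cN$ thus passes from $\beta$ to $s_i\beta$, and it holds for every positive real root by induction on height.

Finally, let $\Sigma\subset\sQ_+$ be the set of pole directions of all the series $\cI(f)$. By \eqref{eq:refl}, $s_i$ preserves $\Sigma\setminus\{\alpha_i\}$. If $\lambda\in\Sigma$ is not a real root, then $W\lambda\subset\Sigma$, so $\lambda\in\sK$.
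\end{proof}

\begin{proposition}\label{Prop:n}
There is a unique $\sn\in\cN[[\zeta]]$ with $\sV=\cI(\sn)$.
\end{proposition}

\begin{proof}
Suppose that $\sn^{\gamma'}\in\cN$ has been found for all $\gamma'<\gamma$, and let $F=\sum_{\gamma'<\gamma}\zeta^{\gamma'}\cI(\sn^{\gamma'})$. We must take $\sn^\gamma=\sV^\gamma-F^\gamma$. Both $\sV$ and $F$ satisfy every $(R_\beta)$, and they agree below degree $\gamma$. So $\sn^\gamma$ has no poles in real directions. By Propositions \ref{Prop:Geom} and \ref{Prop:Psi}(2) and Lemma \ref{Lem:Rec}, it is bounded and its remaining poles are of the allowed kind.
\end{proof}

\subsection{Matching the Two Hecke Actions}
So far $\cH$ has acted only on the equivariant parameters. We now show that $\sn$ has the same symmetry in the quantum parameters. Fix $i$ and put
$$\cP=\Lambda_+(\zeta_i)\Lambda_+(a_i)\oplus\Lambda_-(\zeta_i)\Lambda_-(a_i).$$
On $\cP$ the operator $\sT_i^\zeta$, acting in the variables $\zeta$, coincides with $\sT_i^a$. Let $\cI_0(f)=\phi_i^+\,(f\cdot e_+)+\phi_i^-\,(f\cdot e_-)$. By Proposition \ref{Prop:RankOne}(4), $\cI_0(\cP)=\cA^{++}$. The \emph{level} of a monomial is its total degree in the $\zeta_j$, $j\ne i$.

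We first construct enough admissible series with components in $\cA^{++}$. For $j\in\ZZ$ let $Z_j$ be the series of the rank one operator $\phi^+_{\le1}\zeta_i^{j/2}Y_i^{j/2}\phi^+_{>1}$. Let $\xi_0,\xi_1$ be integral series of positive level whose $i$-components lie in $\Lambda_+(\zeta_i)\Lambda_+(a_i)$. Using ordinary products of series, define
$$F(\xi_0,\xi_1)=\Exp\Big(\frac{\xi_0}{1-q}\Big)\sum_{k,l\ge0}q^{-kl}g_kg_lZ_{k-l},\qquad\text{where }\sum_kg_ku^k=\Exp\frac{u\xi_1}{1-q}.$$

\begin{lemma}\label{Lem:Model}
\textup{(1)} $F(\xi_0,\xi_1)$ is admissible, and its $i$-components lie in $\cA^{++}$.

\noindent\textup{(2)} If $Z\in\cA^{++}$ and $Z/\phi_i^+$ is integral, then $Z=f_0\phi_i^++f_1(Z_1+Z_{-1})$ with integral $f_0,f_1\in\Lambda_+(\zeta_i)\Lambda_+(a_i)$.
\end{lemma}

\begin{proof}
(1) The sum is symmetric in $k,l$, and $Z_j+Z_{-j}\in\cA^{++}$ by Proposition \ref{Prop:RankOne}(2). Introduce an independent commuting variable for each $x_r$, and two more, $u_+$ and $u_-$. The product of all the $E^+(x_r)$ and of $\Exp((u_++u_-)\xi_1/(1-q))$ is admissible. Our sum is obtained from it by twisting with an integer quadratic form, which comes from $-kl$ and from normal ordering, and then substituting monomials for the new variables. Apply Lemma \ref{Lem:Adm}(b).

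(2) The part of (1) which is linear in $\xi_1$ shows that $(Z_1+Z_{-1})/\phi_i^+$ is integral. Its lowest term is $\zeta_i^{-1/2}a_i^{-1/2}$. The elements $1$ and $a_i^{-1/2}$ form a basis of the integral Laurent polynomials over the symmetric ones. So we can remove the lowest terms of $Z$ one after another. The process stops by Proposition \ref{Prop:RankOne}(4).
\end{proof}

\begin{proposition}\label{Prop:Match}
For every $i$, the $i$-components of $\sn$ lie in $\cP$, and those of $\sV$ lie in $\cA^{++}$.
\end{proposition}

\begin{proof}
We argue by induction on the level. At the same time we construct $\xi_0,\xi_1$ such that $\sV=F(\xi_0,\xi_1)$. Based maps of level zero lie in one $SL_2$-orbit, so in level zero $\sV=\phi_i^+$ and $\sn=1$. Assume that all three claims hold below level $l>0$.

Let $\sn'$ be the part of $\sn$ of level less than $l$. Then $\sT_i^\zeta\sn'=\sn'\cdot T_i$, and $\sT_i^\zeta$ commutes with the right action of $\cH$. Hence for $h\in e_\ep\cH e_{\ep'}$ the components of $\sn'\cdot h$ lie in $\Lambda_\ep(\zeta_i)\Lambda_{\ep'}(a_i)$. By Propositions \ref{Prop:Psi}(3) and \ref{Prop:RankOne}(3), all components of $\cI(\sn')$ lie in $\cA^{++}=\cI_0(\cP)$.

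Fix an $s_i$-invariant monomial of level $l$. Let $f$, $v$ and $v'$ be its coefficients in $\sn$, $\sV$ and $F(\xi_0,\xi_1)$. The last two series are admissible and agree below level $l$, so $v-v'=\phi_i^+h/(1-q)$ with $h$ integral. Therefore there are $p,p'\in\cP$ such that
\begin{equation}\label{eq:two}
\cI_0(f+p)=v,\qquad \frac{\cI_0(f+p')}{\phi_i^+}=\frac h{1-q}.
\end{equation}
Solve these equations recursively in powers of $\zeta_i$. The coefficients of $v$ vanish at $q=0$ and $q=\hbar$, where those of $\phi_i^\pm$ are regular. So the coefficients of $f+p$ vanish at both points. Since $\phi_i^-/\phi_i^+$ is integral, the coefficients of $(1-q)(f+p')$ lie in $\QQ(\hbar)[q^{\pm1}]$. Finally, those of $f$ are finite at $q=\infty$ by Proposition \ref{Prop:n}.

The class of $f$ modulo $\cP$ has a unique representative $\bar f$ which has no negative powers of $\zeta_i$ and whose $\zeta_i^0$-coefficient lies in $\Lambda_-(a_i)$. It is found by removing lowest terms. Since $\cP$ is defined over $\QQ(\hbar)$, each coefficient of $\bar f$ is a finite $\QQ(\hbar)$-linear combination of the coefficients of any other representative. Apply this to $f$, $f+p$ and $f+p'$. Every coefficient of $\bar f$ then satisfies the hypotheses of \eqref{eq:twozeros}. Hence $\bar f=0$, that is, $f\in\cP$.

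By \eqref{eq:two}, $v\in\cA^{++}$. Apply Lemma \ref{Lem:Model}(2) to $(1-q)(v-v')$, and add the resulting $f_0,f_1$ to the corresponding components of $\xi_0,\xi_1$. After this is done for all components of level $l$, we have $\sV=F(\xi_0,\xi_1)$ through level $l$.
\end{proof}

\subsection{The Correspondence}
\begin{theorem}\label{Th:Mirror}
For every symmetrizable Kac--Moody algebra $\fg$,
$$\sV_\fg(\zeta,a)=\sV_{\fg^\vee}(a,\zeta)\qquad\text{in }\QQ(q,\hbar)[[\zeta_i,a_i\mid i\in I]].$$
\end{theorem}

\begin{proof}
Let $\sV'(\zeta,a)=\sV_{\fg^\vee}(a,\zeta)$. Let $\sn'$ be the series of Proposition \ref{Prop:n} for $\fg^\vee$, with its arguments exchanged in the same way. By Proposition \ref{Prop:Psi}(1),
$$\sV'=\sum_w\Psi_w(\zeta,a)\,\sT_w^\zeta\sn'.$$
Proposition \ref{Prop:Match} for $\fg^\vee$ gives $\sT_i^\zeta\sn'=\sT_i^a\sn'$ for all $i$. The two actions commute. By induction on length, $\sT^a_{w^{-1}}\sn'$ is defined and equals $\sT_w^\zeta\sn'$. Hence $\sV'=\cI(\sn')$, and $\sV-\sV'=\cI(\sn-\sn')$.

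Suppose that $\sn\ne\sn'$. Choose a nonzero term $f(q)\zeta^\gamma a^\lambda$ of $\sn-\sn'$, first with $|\gamma|$ minimal and then with $|\lambda|$ minimal. The function $f$ is finite at $q=\infty$. It is also the coefficient of $\zeta^\gamma a^\lambda$ in $\sV-\sV'$ and in $\Log\sV-\Log\sV'$. By Proposition \ref{Prop:Geom} for $\fg$ and $\fg^\vee$, it vanishes at $q=0$ and $q=\hbar$, and $(1-q)f$ is a Laurent polynomial. This contradicts \eqref{eq:twozeros}.
\end{proof}

Thus the coefficient of a fixed character $a^\lambda$, summed over all degrees, is a rational function of $\zeta$. It is computed by the single space of based maps of degree $\lambda$ to the dual flag scheme. Table \ref{Tab} summarizes the correspondence; its last two rows are explained in the next section.

\begin{table}[h]
\renewcommand\arraystretch{1.2}
\begin{tabular}{|c|c|}
\hline
Flag scheme of $\fg$ & Flag scheme of $\fg^\vee$\\
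\hline\hline
Quantum parameters $\zeta_i$ & Equivariant parameters\\ \hline
Equivariant parameters $a_i$ & Quantum parameters\\ \hline
Passage to the partial flag scheme $X_J$ & Resonance $\zeta_j=\hbar^{-1}$, $j\in J$\\ \hline
Instanton parameter (affine type) & Loop rotation\\ \hline
\end{tabular}
\vspace{2mm}
\caption{The mirror correspondence. The parameters $q$ and $\hbar$ are unchanged.}\label{Tab}
\end{table}

\textbf{Example.} Take the hyperbolic Cartan matrix $\left(\begin{smallmatrix}2&-3\\-3&2\end{smallmatrix}\right)$. In degree $(1,1)$ there are three fixed points, and \eqref{eq:Jfun} gives
$$V^{(1,1)}=(1-\tau)^2\frac{1-\tau q}{1-q}\Big[\frac{(1-\tau)\,q\,a_1a_2}{(1-q)(1-a_1)(1-a_2)}+\sum_{i\ne j}\frac{qa_i}{1-qa_i}\,\frac{\tau-a_i}{1-a_i}\,\frac{a_i^2a_j}{1-a_i^2a_j}\Big].$$
By Theorem \ref{Th:Mirror}, this one function determines the coefficient of $a_1a_2$ in every degree $(m,n)$. For example, if $m,n>0$, $m\le2n$ and $n\le2m$, that coefficient of $V^{(m,n)}$ is $\tau^{m+n-2}(1-\tau)^3(1-\tau q)q/(1-q)^2$.

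\section{Moduli Spaces of Instantons}\label{Sec:Inst}

\subsection{The Resonance Locus}
Let $W_J$ be finite and put $\Pi_J(a)=\prod_{\alpha\in\Delta_J}\Pi(a^\alpha)$. By Theorem \ref{Th:Mirror}, the coefficient of $a^\lambda$ in $\sV$ is a rational function of $\zeta$ with denominators $1-q^m\zeta^\gamma$, $m\ge0$. So we may set $\zeta_j=\tau$ for all $j\in J$, and expand in the other $\zeta_i$. We denote this operation by a vertical bar. For $\fg^\vee$ it is the analog of the resonance locus of \cite{Kor} with the empty partition.

\begin{theorem}\label{Th:Resonance}
For every symmetrizable $\fg$, with $z_i=\hbar\zeta_i$ for $i\notin J$,
$$V_J(z,a)=\frac{\sV_{\fg^\vee}(a,\zeta)\big|_{\zeta_j=\hbar^{-1},\ j\in J}}{\Pi_J(a)}.$$
\end{theorem}

\begin{proof}
Let $S=\sV|/\Pi_J$. For $j\in J$ the series $\Pi_J(a)/\Pi(a_j)$ is $s_j$-invariant. By Propositions \ref{Prop:Match} and \ref{Prop:RankOne}(5), $S$ is therefore a $W_J$-invariant power series in $a$.

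Let $\sV_{(J)}$ be the part of $\sV$ with $\zeta$-degree in $\sQ_J^\vee$. It is the vertex function of the finite flag variety of type $J$, so it involves only the $a_j$ with $j\in J$. A $W_J$-invariant power series in these variables is constant. The coefficient of $a^0$ in $\sV$ is $1$ by Theorem \ref{Th:Mirror}. Hence $\sV_{(J)}|=\Pi_J$.

Consider the operator $R=\sV_{(J)}^{-1}\sV$. For $j\in J$, both $(\phi_j^+)^{-1}\sV$ and $(\phi_j^+)^{-1}\sV_{(J)}$ satisfy \eqref{eq:refl} with $\ep=+$. That equation expresses invariance under an algebra automorphism, so $R$ satisfies it too. Thus the $\zeta$-support of $R$ is a $W_J$-stable subset of $\sQ_+^\vee$. It meets each coset $d$ of $\sQ^\vee_J$ in a finite set, because the average height of a $W_J$-orbit depends only on $d$. By \eqref{eq:star},
\begin{equation}\label{eq:Sd}
S^d(a)=\sum_{\gamma\in d}\tau^{|\gamma|}R^\gamma(a)\,\frac{\Pi_J(aq^\gamma)}{\Pi_J(a)}.
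\end{equation}

We check the hypotheses of Lemma \ref{Lem:Unique}. By \eqref{eq:Sd} and Proposition \ref{Prop:Geom}, $S^d$ is rational and bounded, and for $d\ne0$ it vanishes at $q=\hbar$. Its poles in $q$ are at roots of unity, on the $H_{\beta,k}$, or in directions belonging to $\Delta_J$. The last kind does not occur, since $S^d$ is a $W_J$-invariant power series. For $\beta\notin\Delta_J$ the operator $R$ satisfies $(R_\beta)$. So $S$ satisfies \eqref{eq:Rec} with the constant $C^\varnothing_{\beta,k}\Pi_J(s_\beta a)/\Pi_J(a)$. This equals $C^J_{\beta,k}$, because $\Pi(x)=\Phi(qx/(1-q))$.

For $\lambda\ne0$ the coefficient of $a^\lambda$ in $\sV$ is a rational function of $\zeta$ whose numerator vanishes at $q=0$. Hence $S=1$ at $q=0$. The coefficient of $a^\lambda$ in $(1-q)\Log\sV$ is a rational function of $\zeta$ with an integral numerator. The substitution $\zeta_j=\tau$ commutes with $\Log$ and creates only denominators $1-q^m\tau^l$ with $l>0$. Since $\Pi_J$ is admissible, $(1-q)\Log S$ is regular at roots of unity.
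\end{proof}

\subsection{Finite and Affine Types}
Let $\fg$ be of finite or affine type, with connected diagram. In the affine case let $\delta$ and $\delta^\vee$ be the minimal imaginary root and coroot. Put
$$\Theta_r=\prod_{\beta\in\Dre}\frac{1-x_{\beta,r}}{1-\hbar x_{\beta,r}},\qquad \omega_r=\Log\frac{\Theta_r}{\ct\Theta_r}.$$
Here $\ct$ keeps the terms with $\zeta$-degree in $\ZZ\delta^\vee$; in finite type $\ct\Theta_r=1$. Within a single slope, $\Exp$ and $\Log$ treat the commuting operators $x_{\alpha_i,r}$ as variables.

\begin{theorem}\label{Th:Product}
In finite and affine types, including twisted ones,
\begin{equation}\label{eq:Product}
\sV_\fg=\prod_{r\in\QQ_{>0}}\Exp\Big(\frac{1-q/\hbar}{1-q}\,\omega_r\Big).
\end{equation}
\end{theorem}

\begin{proof}
Let $P$ be the right side. The cone $\sK$ is $0$ or $\ZZ_{\ge0}\delta$, so $\sn$ is $W$-invariant in $a$. By Proposition \ref{Prop:Match} it is also $W$-invariant in $\zeta$. Hence it depends only on the central monomials $\zeta^{\delta^\vee}$ and $a^\delta$. It follows that $\sV=\sn\,\varepsilon(\Psi)$, where $\varepsilon$ is the character $T_i\mapsto\tau$ of $\cH$.

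By Lemma \ref{Lem:B}(3), the series $\varepsilon(B_r)/\prod_\beta c(x_{\beta,r})$ is $W$-invariant. So it too depends only on central monomials, and its coefficients do not involve $q$. Therefore $\sV=gP$, where $g$ is a series in $\zeta^{\delta^\vee}$ and $a^\delta$ whose coefficients are finite at $q=\infty$.

The series $P$ is admissible by Lemma \ref{Lem:Adm}(b), and $P=1$ at $q=\hbar$. To find its value at $q=0$, expand it as in \eqref{eq:chains}. The form $(\cdot,\cdot)$ is positive outside $\ZZ\delta^\vee$, so only chains of imaginary degrees survive. At $q=0$ the factor of slope $r$ has the coefficients of $\Theta_r/\ct\Theta_r$, which vanish in nonzero imaginary degrees. So $P=1$ at $q=0$. The lowest coefficient of $g-1$ now satisfies the hypotheses of \eqref{eq:twozeros}, and $g=1$.
\end{proof}

\textbf{Remark.} In each degree \eqref{eq:Product} is a finite sum of the form \eqref{eq:chains}. The series $\ct\Theta_r$ is given by Macdonald's constant term identity \cite{Ch,Mac}. For instance, for the untwisted affine algebra of a simply laced group with exponents $m_j$, and for $r=n/m$ in lowest terms and $d_i=1$,
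$$\omega_r=(\hbar-1)\Big(\sum_{\beta\in\Dre}x_{\beta,r}+\sum_j(1-\hbar^{m_j})\sum_{k\ge1}\zeta^{km\delta^\vee}Y^{kn\delta}\Big).$$

\textbf{Remark.} Formula \eqref{eq:Product} does not extend to indefinite type, whatever factors are attached to the imaginary roots. In the hyperbolic example above, the monomial $\zeta_1\zeta_2a_1^2a_2$ could only come from $x_{\alpha_2,1}x_{\alpha_1,2}=\zeta_1\zeta_2Y_1^2Y_2$. Its coefficient would not vanish at $q=0$.

\subsection{Instantons for an Arbitrary Gauge Group}
Let $G$ be simple and simply connected, and let $\fg$ be its untwisted affine algebra, with affine node $0$. For $J=I\setminus\{0\}$, based maps of degree $d$ to $X_J$ are $G$-bundles on $\PP^1\times\PP^1$ with $c_2=d$, framed at infinity \cite{At,BFG}. The two coordinates of the plane have weights $q$ and $a^\delta$, and the $a_j$ with $j\in J$ are the Coulomb parameters. We take the generating series $\mathcal Z_G(\mathfrak p)=\sum_d\mathfrak p^dV_J^d$ of the $\chi_y$-genera of these spaces as the K-theoretic partition function with adjoint matter. Smaller sets $J$ give bundles with a parabolic structure along a line, that is, surface defects. Theorems \ref{Th:Mirror}, \ref{Th:Resonance} and \ref{Th:Product} compute all of these series. In particular:

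\begin{corollary}\label{Cor:Inst}
For every simple $G$,
$$\mathcal Z_G(\mathfrak p)=\prod_{\alpha\in\Delta_J}\frac{(qa^\alpha;q)_\infty}{(qa^\alpha/\hbar;q)_\infty}\cdot\Bigg[\prod_{r\in\QQ_{>0}}\Exp\Big(\frac{1-q/\hbar}{1-q}\,\omega_r\Big)\Bigg]_{\zeta_0=\mathfrak p/\hbar,\ \ \zeta_j=1/\hbar\ (j\ne0)},$$
where the product is brought to normal order before the substitution. The coefficient of each monomial $a^\lambda$ in $\mathcal Z_G$ is a rational function of $\mathfrak p$.
\end{corollary}

\textbf{Example.} For every $G$, the coefficient of $a_0$ in $\mathcal Z_G$ is
$$\frac{(1-\tau)(1-\tau q)}{1-q}\cdot\frac{q\,\mathfrak p}{1-\tau q\,\mathfrak p}.$$
It is computed by the lines through the base point of the dual flag scheme.

\textbf{Remark.} Our series count honest bundles. For $SL_n$ the ADHM and affine Laumon spaces of \cite{Kor,Sh} also contain sheaves which are not locally free. We expect these to contribute an explicit factor independent of the Coulomb parameters, as in \eqref{eq:phi}. We neither prove nor use this comparison.

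\appendix
\section{Difference Equations for $T^*\PP^1$}\label{Sec:P1}
We prove Proposition \ref{Prop:RankOne}. Let $F^+(\zeta,a)$ be the first hypergeometric expression in \eqref{eq:phi}, and let $F^-$ be obtained from it by $\hbar\leftrightarrow\tau$. Heine's transformations \cite[(III.1), (III.3)]{GR} give the second expression, and show that $F^\pm$ is symmetric in $\zeta,a$. In particular $F^\pm-1$ is divisible by $\zeta a$.

\subsection{Contiguous Relations}
Put $g^{\ep\ep'}(x)=\hat E^\ep(qx)/\hat E^{\ep'}(x)$. Thus
$$g^{++}(x)=\frac{(1-\hbar x)(1-q\tau x)}{(1-x)(1-qx)},\qquad g^{-+}(x)=-\tau\frac{(1-\hbar x)(1-q\hbar x)}{(1-x)(1-qx)}.$$
We claim that
\begin{equation}\label{eq:contig}
(1+g^{\ep\ep'}(0)\zeta)F^{\ep'}(\zeta,a)=F^\ep(\zeta,a/q)+\zeta g^{\ep\ep'}(a)F^\ep(\zeta,qa).
\end{equation}
For $(\ep,\ep')=(+,+)$, exchange $\zeta$ and $a$. The claim becomes the difference equation
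$$(1+a)(1-\zeta)f(\zeta)=(1-\tau\zeta)f(\zeta/q)+a(1-\hbar\zeta)f(q\zeta)$$
of $f={}_2\phi_1(\hbar,\hbar a;qa;q,q\tau\zeta)$. For $(-,+)$ use $F^-=(1-\tau\zeta)\Pi(\zeta)\,{}_2\phi_1(q\hbar,q\hbar a;qa;q,\tau\zeta)$. After division by $(1-\tau\zeta)\Pi(\zeta)$, the coefficients of $\zeta^n$ agree because
$$(1-\hbar q^n)(1-aq^n)-(1-q^n)(1-\hbar aq^n)=q^n(1-\hbar)(1-a).$$
The other two cases follow by $\hbar\leftrightarrow\tau$.

For $u=(m,n)$ put $X_u=q^{mn/4}\zeta^{m/2}Y^{n/2}$, $x_u=X_u^2$ and $\sm_u=X_u+X_u^{-1}$. Call $u,v\in\ZZ_{\ge0}^2$ \emph{neighbors} if $\det(u,v)=1$. Then $X_vX_u=q^{1/4}X_{u+v}=q^{1/2}X_uX_v$. Let $F^\pm(u,v)$ be $F^\pm(x_u,x_v)$ with the powers of $x_u$ placed on the left. Put $d_u^{\ep\ep'}=X_u^{-1}+g^{\ep\ep'}(0)X_u$, so that $d_u^{\ep\ep}=\sm_u$. Equation \eqref{eq:contig} and its transpose read
\begin{align}
d_u^{\ep\ep'}F^{\ep'}(u,v)&=F^\ep(u,v)\big(X_u^{-1}+X_ug^{\ep\ep'}(x_v)\big),\label{eq:C1}\\
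F^{\ep'}(u,v)\,d_v^{\ep\ep'}&=\big(X_v^{-1}+g^{\ep\ep'}(x_u)X_v\big)F^\ep(u,v).\label{eq:C2}
\end{align}

\subsection{The Product Formula}
Fix a sign and omit it. We claim that for neighbors $u,v$ and $w=u+v$,
\begin{equation}\label{eq:Farey}
F(u,v)=F(u,w)\,E(x_w)\,F(w,v).
\end{equation}
By \eqref{eq:C2}, conjugation by $F(w,v)$ sends $\sm_v$ to $X_v^{-1}+g(x_w)X_v$. Conjugation by $E(x_w)$ sends this to
$$X_v+X_v^{-1}g(x_w)=\frac{q^{1/2}M\sm_w-\sm_wM}{q^{3/4}-q^{-1/4}},\qquad M=X_u^{-1}+X_ug(x_w).$$
By \eqref{eq:C1} and \eqref{eq:C2}, conjugation by $F(u,w)$ sends $M$ to $\sm_u$, and $\sm_w$ to $M'=X_w^{-1}+g(x_u)X_w$. The final result is
$$\frac{q^{1/2}\sm_uM'-M'\sm_u}{q^{3/4}-q^{-1/4}}=X_v^{-1}+g(x_u)X_v.$$
So both sides of \eqref{eq:Farey} conjugate $\sm_v$ in the same way. A series in $x_u,x_v$ which commutes with $\sm_v$ depends only on $x_v$, and both sides are $1$ modulo $x_u$. This proves \eqref{eq:Farey}.

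By iteration, $F(u,v)$ is the ordered product of the $E(x_w)$ over all primitive $w$ strictly between $u$ and $v$. In particular $F^\pm=\phi^\pm$. By \eqref{eq:C2},
$$(1-\hbar a)\phi^-(\zeta,a)=\phi^+(\zeta/q,a)+a\,g^{+-}(\zeta)\,\phi^+(q\zeta,a).$$
Since $\phi^+$ is admissible, the quotients $\phi^+(q^{\pm1}\zeta,a)/\phi^+(\zeta,a)$ are integral. Hence so is $\phi^-/\phi^+$. This proves (1).

\subsection{The Spaces $\cA^{\ep\ep'}$}
The map $R\mapsto\hat E^\ep s(R)(\hat E^{\ep'})^{-1}$ is an involution. This follows from $g^{++}(1/x)=g^{++}(x/q)$ and from $\rho(x)\rho(1/x)=1$, where $\rho=\hat E^-/\hat E^+$. It exchanges $\zeta^{-1/2}$ and $\zeta^{1/2}g^{\ep\ep'}(Y)$. It fixes $\Lambda_+(Y)$ when $\ep=\ep'$, and $\Lambda_-(Y)$ when $(\ep,\ep')=(-,+)$. So \eqref{eq:C1} and \eqref{eq:C2}, with $u=(1,0)$ and $v=(0,1)$, give
\begin{equation}\label{eq:base}
d_u^{\ep\ep'}\phi^{\ep'}\in\cA^{\ep\ep'},\qquad\phi^\ep\sm_v\in\cA^{\ep\ep},\qquad\phi^-d_v^{+-}\in\cA^{-+}.
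\end{equation}
Taking $\circ$-products proves (3).

For primitive $u$ put $Z_u^{\ep\ep'}=\phi^\ep_{\le u}d_u^{\ep\ep'}\phi^{\ep'}_{>u}$, where the partial products are taken up to and beyond the slope of $u$. If $u,v$ are neighbors, then \eqref{eq:C1} gives
$$Z_u^{\ep\ep'}=\phi^\ep_{<v}M_u\phi^{\ep'}_{\ge v},\qquad M_u=X_u^{-1}+X_ug^{\ep\ep'}(x_v).$$
The same holds with $u+v$ in place of $u$. Since $q^{1/2}\sm_vM_u-M_u\sm_v=(q^{3/4}-q^{-1/4})M_{u+v}$, we obtain
$$(q^{3/4}-q^{-1/4})Z_{u+v}^{\ep\ep'}=q^{1/2}Z_v^{\ep\ep}\circ Z_u^{\ep\ep'}-Z_u^{\ep\ep'}\circ Z_v^{\ep'\ep'}.$$
By induction from \eqref{eq:base}, $Z_u^{\ep\ep'}\in\cA^{\ep\ep'}$ for every positive rational slope. Now $E^+\Lambda^{\ep\ep}=E^\ep\Lambda_+$, while $E^+\Lambda^{\ep\ep'}=E^\ep d^{\ep\ep'}\Lambda_+$ for $\ep\ne\ep'$. As $\sm_u$ generates $\Lambda_+(x_u)$, this proves (2).

For $Z\in\cA^{++}$, the operators $Z$, $Z(\phi^+)^{-1}$ and $(\phi^+)^{-1}Z$ have the same lowest term in $\zeta$. Definition \ref{Def:A} therefore gives the first claim of (4). The direct sum in (4) lies in $\cA^{++}$ by (3), and it realizes every allowed lowest term. So it is all of $\cA^{++}$.

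Finally, by symmetry $\phi^+=\Pi(a)\,{}_2\phi_1(\hbar,\hbar\zeta;q\zeta;q,q\tau a)$, which equals $\Pi(a)$ at $\zeta=\tau$. The analogous formula shows that the coefficients of $\phi^-$ are regular at $\zeta=\tau$, where $\Lambda_-(\zeta)$ vanishes. So (5) follows from (4). \qed

\begin{thebibliography}{DLNW}
\bibitem[AO]{AO} M. Aganagic and A. Okounkov, \emph{Elliptic stable envelopes}, J. Amer. Math. Soc. \textbf{34} (2021).
\bibitem[At]{At} M. Atiyah, \emph{Instantons in two and four dimensions}, Comm. Math. Phys. \textbf{93} (1984).
\bibitem[BD]{BD} T. M. Botta and H. Dinkins, \emph{Vertex functions for bow varieties and their mirror symmetry}, arXiv:2507.13219.
\bibitem[BF]{BF} A. Braverman and M. Finkelberg, \emph{Semi-infinite Schubert varieties and quantum K-theory of flag manifolds}, J. Amer. Math. Soc. \textbf{27} (2014).
\bibitem[BFG]{BFG} A. Braverman, M. Finkelberg and D. Gaitsgory, \emph{Uhlenbeck spaces via affine Lie algebras}, Progr. Math. \textbf{244} (2006).
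\bibitem[BFS]{BFS} A. Braverman, M. Finkelberg and J. Shiraishi, \emph{Macdonald polynomials, Laumon spaces and perverse coherent sheaves}, Contemp. Math. \textbf{610} (2014).
\bibitem[BKP]{BKP} A. Braverman, D. Kazhdan and M. Patnaik, \emph{Iwahori--Hecke algebras for $p$-adic loop groups}, Invent. Math. \textbf{204} (2016).
\bibitem[BSY]{BSY} J.-P. Brasselet, J. Sch\"urmann and S. Yokura, \emph{Hirzebruch classes and motivic Chern classes for singular spaces}, J. Topol. Anal. \textbf{2} (2010).
\bibitem[Ch]{Ch} I. Cherednik, \emph{Double affine Hecke algebras}, Cambridge University Press, 2005.
\bibitem[Din]{Din} H. Dinkins, \emph{3d mirror symmetry of the cotangent bundle of the full flag variety}, arXiv:2011.08603.
\bibitem[DLNW]{DLNW} Z. Duan, K. Lee, J. Nahmgoong and X. Wang, \emph{Twisted 6d $(2,0)$ SCFTs on a circle}, arXiv:2103.06044.
\bibitem[GKV]{GKV} V. Ginzburg, M. Kapranov and E. Vasserot, \emph{Residue construction of Hecke algebras}, Adv. Math. \textbf{128} (1997).
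\bibitem[GL]{GL} A. Givental and Y.-P. Lee, \emph{Quantum K-theory on flag manifolds, finite-difference Toda lattices and quantum groups}, Invent. Math. \textbf{151} (2003).
\bibitem[GMN]{GMN} D. Gaiotto, G. Moore and A. Neitzke, \emph{Framed BPS states}, arXiv:1006.0146.
\bibitem[GR]{GR} G. Gasper and M. Rahman, \emph{Basic hypergeometric series}, 2nd ed., Cambridge University Press, 2004.
\bibitem[GW]{GW} D. Gaiotto and E. Witten, \emph{S-duality of boundary conditions in $\mathcal N=4$ super Yang--Mills theory}, Adv. Theor. Math. Phys. \textbf{13} (2009).
\bibitem[Kac]{Kac} V. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.
\bibitem[Kas]{Kas} M. Kashiwara, \emph{The flag manifold of Kac--Moody Lie algebra}, in: Algebraic analysis, geometry, and number theory, Johns Hopkins University Press, 1989.
\bibitem[Kor1]{Kor} P. Koroteev, \emph{A-type quiver varieties and ADHM moduli spaces}, arXiv:1805.00986.
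\bibitem[Kor2]{Kor2} P. Koroteev, \emph{The diamond of integrability}, arXiv:2612.14966.
\bibitem[KS]{KS} M. Kontsevich and Y. Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. \textbf{5} (2011).
\bibitem[Kum]{Kum} S. Kumar, \emph{Kac--Moody groups, their flag varieties and representation theory}, Birkh\"auser, 2002.
\bibitem[Lee]{Lee} N. Lee, \emph{Ruijsenaars--Schneider model and defects in 5d $\mathcal N=1^*$ theory}, arXiv:2612.49761.
\bibitem[Mac]{Mac} I. G. Macdonald, \emph{A formal identity for affine root systems}, Amer. Math. Soc. Transl. Ser. 2 \textbf{210} (2003).
\bibitem[NS]{NS} M. Noumi and J. Shiraishi, \emph{A direct approach to the bispectral problem for the Ruijsenaars--Macdonald $q$-difference operators}, arXiv:1206.5364.
\bibitem[Ok]{Ok} A. Okounkov, \emph{Lectures on K-theoretic computations in enumerative geometry}, arXiv:1512.07363.
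\bibitem[OS]{OS} A. Okounkov and A. Smirnov, \emph{Quantum difference equation for Nakajima varieties}, Invent. Math. \textbf{229} (2022).
\bibitem[RW]{RW} R. Rim\'anyi and A. Weber, \emph{Elliptic classes on Langlands dual flag varieties}, Commun. Contemp. Math. \textbf{24} (2022).
\bibitem[Sh]{Sh} J. Shiraishi, \emph{Affine screening operators, affine Laumon spaces and conjectures concerning non-stationary Ruijsenaars functions}, J. Integrable Syst. \textbf{4} (2019).
\end{thebibliography}

\end{document}
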